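\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathbf d}
\newcommand{\Gr}{\mathsf G}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\law}{\stackrel{law}{\longrightarrow}}

\begin{document}

\begin{center}
{\Large\bf Sinai's walk and the infinite valley}\\[5pt]
{\Large\bf for a planar random walk in random environment}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\sc Abstract:} We study a non-reversible random walk in a weakly disordered i.i.d.\ environment on $\Z^2$, whose law is invariant under a quarter turn. We show that its radial motion, on the scale $\log\log|x|$, is that of Sinai's walk. Observed on the circles of radii $\exp(e^j)$, the walk obeys the theorems of Sinai and Golosov, and its centered empirical distribution converges to the equilibrium of an infinite valley. We also prove that the logarithm of the local time at the origin, divided by $\sqrt{2\log\log n}$, converges to the modulus of a standard Gaussian variable. None of the limits depends on the law of the environment.

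\medskip
\noindent{\sc R\'esum\'e:} Pour une marche plane en milieu i.i.d.\ faiblement d\'esordonn\'e et invariant en loi par quart de tour, le mouvement radial \`a l'\'echelle $\log\log|x|$ est celui de la marche de Sina\"\i. Nous obtenons sa localisation dans une vall\'ee infinie, ainsi que la loi limite du logarithme du temps local.

\section{Introduction and statement of the results}

Let $\zeta_x=(\zeta_x(e))_{|e|=1}$, $x\in\Z^2$, be i.i.d.\ random vectors with $|\zeta_x(e)|\le1$ and $\sum_e\zeta_x(e)=0$. For $0<\delta<1/8$, put
$$\omega_x(e)=\tfrac14+\delta\,\zeta_x(e).$$
Given $\omega$, the random walk in random environment (RWRE) is the Markov chain $(X_n)$ which steps from $x$ to $x+e$ with probability $\omega_x(e)$. We write $P^x_\omega$ for its law when $X_0=x$, and $P_\omega=P^0_\omega$. The law of $\omega$ is $P$, and $\PP$ is the joint law of $\omega$ and of the walk started at $0$. We make three assumptions throughout:
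\begin{gather}
\text{the law of $\zeta_0$ is invariant under the rotation by $\pi/2$,}\label{sym}\\
P[\zeta_0(e_1)\ne\zeta_0(-e_1)]>0,\label{nondeg}\\
\delta\le\delta_0,\label{small}
\end{gather}
where $\delta_0>0$ depends only on the law of $\zeta_0$. The first removes any preferred direction. The second says that there is a random drift. The third is needed for our method, and we prove nothing about strong disorder. The parameter $\delta$ stays fixed in all limits.

In dimension one, a recurrent RWRE is strongly localized. Sinai \cite{Si} showed that it lives on the scale $(\log n)^2$, and Golosov \cite{Go} that it stays at tight distance from the bottom of a valley of the potential. Gantert, Peres and Shi \cite{GPS} proved that its centered empirical distribution converges to the equilibrium of Golosov's infinite valley. In higher dimensions an i.i.d.\ environment has no potential, and the examples of Sinai's behaviour given by Durrett \cite{Du} rely on long range correlations. In dimension at least three, weakly disordered isotropic walks are diffusive and transient; see Bricmont and Kupiainen \cite{BK}, Sznitman and Zeitouni \cite{SZ}, Bolthausen and Zeitouni \cite{BZ}, and Baur and Bolthausen \cite{BB}. These works do not cover dimension two, which is critical. There Luck \cite{Lu}, Derrida and Luck \cite{DL} and Fisher \cite{Fi} predicted that the effective disorder vanishes logarithmically and that the walk is diffusive.

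One might then expect the local time $\xi(n,x):=|\{0\le i\le n:X_i=x\}|$ to behave as for the simple random walk, where $\xi(n,0)/\log n$ has an exponential limit law \cite{ET}. It does not.

\begin{theorem}\label{t:loc}
Let $N$ be a standard Gaussian variable. Under $\PP$,
\begin{equation}
\frac{\log\xi(n,0)}{\sqrt{2\log\log n}}\ \law\ |N|,\qquad n\to\infty .
\end{equation}
Moreover,
\begin{equation}
\limsup_{n\to\infty}\frac{\log\xi(n,0)}{\sqrt{\log\log n\cdot\log\log\log\log n}}=2\qquad\PP\text{-a.s.}
\end{equation}
\end{theorem}

Thus the walk is recurrent, but it returns only $(\log n)^{o(1)}$ times. The reason is that a Brownian potential appears in the variable $\log\log|x|$. To describe its effect, define the circles
$$\cC_j:=\{x\in\Z^2:R_j\le|x|<R_j+1\},\qquad R_j:=\exp(e^j),\quad j\ge0.$$
Let $Y_0,Y_1,\dots$ be the indices of the circles successively visited by the RWRE, with immediate repetitions deleted. Then $(Y_n)$ is a nearest neighbour path on $\Z_+$, started and reflected at $0$. Its local time is $\Xi(n,j):=|\{0\le i\le n:Y_i=j\}|$. For the simple random walk, $(Y_n)$ drifts towards $0$, since its probability of stepping outwards tends to $1/(1+e)$.

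Let $(\widetilde V(t),t\ge0)$ and $(\widetilde V(-t),t\ge0)$ be independent copies of $\sqrt2$ times a three-dimensional Bessel process started at $0$. This is the infinite valley of a Brownian potential; see Tanaka \cite{Ta}. With $\mathsf u$ independent and uniform on $[0,1]$, set
\begin{equation}\label{nu}
\widetilde c_j:=\Big(\int_j^{j+1}e^{\widetilde V(t-\mathsf u)}dt\Big)^{-1},\qquad
\nu(j):=\frac{\widetilde c_{j-1}+\widetilde c_j}{2\sum_{i\in\Z}\widetilde c_i},\qquad j\in\Z .
\end{equation}
Our main result is the following.

\begin{theorem}\label{t:main}
There are integers $b_n=b_n(\omega)$ such that the following holds under $\PP$.
\begin{itemize}
\item[(a)] The sequence $(Y_n-b_n)$ is tight, and $Y_n/(\log n)^2$ converges in distribution to the law with Laplace transform $\lambda\mapsto\tanh(\sqrt\lambda)/\sqrt\lambda$.
\item[(b)] As random elements of $\ell^1(\Z)$,
\begin{equation}
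\Big\{\frac{\Xi(n,b_n+j)}n,\ j\in\Z\Big\}\ \law\ \nu,\qquad n\to\infty .
\end{equation}
\end{itemize}
\end{theorem}

\begin{corollary}
For every continuous and shift-invariant $f:\ell^1(\Z)\to\R$, we have $f(\Xi(n,\cdot)/n)\law f(\nu)$.
\end{corollary}

\noindent{\bf Example (The most visited circle).} We get $\max_j\Xi(n,j)/n\law\max_j\nu(j)$. So a positive fraction of the first $n$ passages between circles end on a single circle, and the iterated logarithm of its radius is of order $(\log n)^2$.

\medskip
Sections \ref{s:main} and \ref{s:loc} deduce the theorems from two lemmas. Section \ref{s:rg} sets up a renormalization of the harmonic functions of the walk, and Sections \ref{s:apriori} and \ref{s:key} use it to prove the lemmas. The expansion from scale to scale, with a separate treatment of bad regions, goes back to \cite{BK,SZ,BZ}. The flow equation (\ref{flow}) is a rigorous form of the one-loop calculation in \cite{Lu,Fi}.

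\section{Proof of Theorem \ref{t:main}}\label{s:main}

Let $\Pi u(x):=\sum_e\omega_x(e)u(x+e)$. A function $u$ on the lattice is \emph{harmonic} in a set if $\Pi u=u$ there. Let $B(x,R)$ be the closed Euclidean ball in the lattice, $B_R:=B(0,R)$, $\tau_R$ the exit time from $B_R$, and $\Gr_R$ the Green function of the walk killed at time $\tau_R$. Constants $C,c$ depend only on the law of $\zeta_0$, while $C_\omega$ denotes a finite random variable. All may change from line to line.

The proof rests on the following lemma, which provides a scale function.

\begin{lemma}\label{l:key}
On an extension of the space of environments there is a Brownian motion $W$, with ${\rm Var}\,W(t)=2t$, such that the following holds almost surely. There are a site $z$, a function $a$ on $\Z^2$ with $\Pi a-a=\one_{\{z\}}$, and a step function $V$ on $[0,\infty)$, all determined by $\omega$, such that
\begin{gather}
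\Big|a(x)-\int_0^te^{V(s)}ds\Big|\le C_\omega\exp(-t^{2/3}),\qquad t=\log\log|x|\ge1,\label{scale}\\
|(V-W)(t)-(V-W)(s)|\le C_\omega(1+t)^{-0.1}(1+t-s)^{0.45},\qquad0\le s\le t.\label{VW}
\end{gather}
\end{lemma}

We also need some rough estimates.

\begin{lemma}\label{l:rough}
Almost surely, for all large $R$:
\begin{itemize}
\item[(a)] $\Gr_R(0,0)\le R^{1/10}$;
\item[(b)] $E_\omega[\tau_R]\le R^C$;
\item[(c)] if $u\ge0$ is harmonic in $\{R/4\le|x|\le4R\}$, then $u(x)\le Cu(y)$ whenever $R\le|x|,|y|\le R+1$.
\end{itemize}
\end{lemma}

We now prove Theorem \ref{t:main} in four steps. Let $b=b_n$ be the integer part of the first point at which $V$ attains its minimum, before it first rises by $h:=\log n$ above its running minimum.

\medskip\noindent
(i) \emph{Ruin probabilities.} Put $s_j:=\int_0^je^V$, $c_j:=1/(s_{j+1}-s_j)$, $c_{-1}:=0$ and $\mu_j:=c_{j-1}+c_j$. Since $|V(t)|\le C_\omega+t^{0.6}$, (\ref{scale}) gives $a=s_j+o(1/\mu_j)$ on $\cC_j$. By optional stopping, for $i<j<l$ and $x\in\cC_j$,
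\begin{equation}\label{ruin}
P^x_\omega[\cC_l\text{ before }\cC_i]\sim\frac{s_j-s_i}{s_l-s_i},\qquad
P^x_\omega[\cC_i\text{ before }\cC_l]\sim\frac{s_l-s_j}{s_l-s_i},
\end{equation}
uniformly as $i\to\infty$. So there is $j_0(\omega)$ such that, for distinct $j,l>j_0$ and whatever the past, the probability that $Y$ goes from $j$ to $l$ without returning to $j$ is comparable to $1/(\mu_j|s_l-s_j|)$. Hence, for $j\ne b$, uniformly in the starting point of the RWRE,
\begin{align}
E_\omega[\text{number of visits of $Y$ to $j$ before it hits }b]&\le C_\omega\,\mu_j|s_b-s_j|,\label{vis}\\
P_\omega[\text{an excursion of $Y$ from $b$ visits }j]&\le\frac{C_\omega}{\mu_b|s_b-s_j|}.\label{exc}
\end{align}
When $b>j_0+1$, these bounds extend to the finitely many $j\le j_0$ by ellipticity.

\medskip\noindent
(ii) \emph{The valley.} Let $\hat b$ be the location of the minimum of $W$ before its first rise by $h$. We recall some classical facts; see \cite{Ta} and \cite[Chapters VII and XII]{RY}. Decompose $W$ into excursions above its running minimum. The excursion which starts at $\hat b$ is a copy of $\widetilde V$ until it reaches height $h$. The earlier excursions, read backwards, form an independent Poisson process of excursions lower than $h$, killed at an exponential local time of mean $h$.

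With probability $1-O(\lambda/h)$, the last $\lambda$ units of local time can therefore be coupled with a reversed first passage path. By Williams' theorem, this is a copy of $\widetilde V$ up to its last passage at $\lambda$. The remaining excursions are independent of these, and their total length is $h^2$ times a variable with a fixed density. Consequently
\begin{equation}\label{bessel}
\big(W(\hat b+\cdot)-W(\hat b),\ \hat b-\lfloor\hat b\rfloor\big)\ \law\ (\widetilde V,\mathsf u).
\end{equation}
The time of the first rise, divided by $h^2$, has Laplace transform $1/\cosh\sqrt\lambda$. Its part after $\hat b$ has transform $\sqrt\lambda/\sinh\sqrt\lambda$. So $\hat b/h^2$ has the law stated in (a).

Next, with probability close to $1$ if $\alpha$ is small and $A$ is large, uniformly in large $n$, there is $\hat c$ such that $\alpha h^2\le\hat b<\hat c\le h^2/\alpha$ and
\begin{gather*}
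W(\hat c)-W(\hat b)=(1+\alpha)h,\qquad\max_{s\le t\le\hat b}(W(t)-W(s))\le(1-\alpha)h,\\
W(t)-W(\hat b)\ge\max(|t-\hat b|^{0.47}-A,\,0)\quad\text{for }t\le\hat c .
\end{gather*}
The first line follows by scaling. For the second, use the above coupling with $\lambda$ a small multiple of $h$, and the fact that $\widetilde V(t)/|t|^{0.47}\to\infty$. Outside the coupled part, $W-W(\hat b)$ is at least a small multiple of $h$.

By (\ref{VW}), the increments of $V$ and of $W$ between $\hat b$ and $t$ differ by $o(1)(1+|t-\hat b|)^{0.45}$. So the minimizers of $V$ and $W$ differ by $o(1)$ in probability, and $b=\lfloor\hat b\rfloor$ with probability tending to $1$. By (\ref{bessel}), in the sense of finite-dimensional distributions,
\begin{equation}\label{cond}
(e^{V(\hat b)}c_{b+j})_{j\in\Z}\ \law\ (\widetilde c_j)_{j\in\Z}.
\end{equation}
Put $l:=\lfloor\hat c\rfloor$. Since $V$ oscillates by $o(h)$ on unit subintervals of $[0,\hat c+1]$, we have on the above event, for large $n$,
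\begin{equation}\label{depth}
\sum_{j<b}\mu_j(s_b-s_j)\le n^{1-\alpha/2},\qquad\mu_b(s_l-s_b)\ge n^{1+\alpha/2}.
\end{equation}
Finally, $\sum_{j<l,\,|j-b|>M}\mu_j/\mu_b\to0$ in probability, as $n\to\infty$ and then $M\to\infty$.

\medskip\noindent
(iii) \emph{Localization.} Let $T$ be the first time at which $Y$ hits $b$. By (\ref{vis}), (\ref{exc}) and (\ref{depth}), with high probability $T=o(n)$ and $Y$ does not reach $l$ by time $n$. Fix $j\ne b$. For $x\in\cC_b$, let $u_i(x)$ be the probability that the excursion of $Y$ begun with the RWRE at $x$ has not ended after $i$ steps and is then at $j$. The function $u_i$ extends to a nonnegative harmonic function between $\cC_{b-1}$ and $\cC_{b+1}$. Decomposing at the last visit to $b$, and using Lemma \ref{l:rough}(c), (\ref{vis}) and (\ref{exc}), we get for any $n'$ and $x_0\in\cC_b$
$$P_\omega[Y_{n'}=j,\ T\le n']\le\sum_i\max_{\cC_b}u_i\le C\sum_iu_i(x_0)\le C_\omega\frac{\mu_j}{\mu_b}.$$
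Together with (ii), this proves (a). It also shows that $n^{-1}\sum_{|j|>M}\Xi(n,b+j)\to0$ in probability, as $n\to\infty$ and then $M\to\infty$.

\medskip\noindent
(iv) \emph{The profile.} Let $|j-b|\le M$. The number of steps of $Y$ from $j$ to $j+1$ up to time $n$ differs from its compensator by a martingale of variance at most $n$. By (\ref{ruin}), it equals $\Xi(n,j)c_j/\mu_j+o(n)$ in probability. Likewise the number of steps from $j+1$ to $j$ is $\Xi(n,j+1)c_j/\mu_{j+1}+o(n)$. These two numbers differ by at most one. By (\ref{cond}), $\Xi(n,\cdot)$ is therefore asymptotically proportional to $\mu$ on $[b-M,b+M]$. Letting $M\to\infty$ and using (iii) and (\ref{cond}), we obtain (b).\qed

\section{Proof of Theorem \ref{t:loc}}\label{s:loc}

Here the $O(\cdot)$ terms have random constants. Let $W^*(t):=\max_{[0,t]}W$. By optional stopping and (\ref{scale}),
$$\Gr_{R_j}(z,z)=E^z_\omega[a(X_{\tau_{R_j}})]-a(z)=s_j+O(1).$$
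By ellipticity, $\Gr_R(0,0)/\Gr_R(z,z)$ stays bounded away from $0$ and $\infty$. So (\ref{VW}) gives $\log\Gr_{R_j}(0,0)=W^*(j)+O(j^{0.4})$. Under $P_\omega$, the variable $\xi(\tau_{R_j},0)$ is geometric with mean $\Gr_{R_j}(0,0)$. By the Borel--Cantelli lemma, it is eventually within a factor $j^2$ of its mean. By Lemma \ref{l:rough}(b) and Borel--Cantelli, eventually $R_j\le\tau_{R_j}\le R_j^{C+1}$, so that $\log\log\tau_{R_j}=j+O(1)$. Since $\xi(n,0)$ is monotone in $n$,
\begin{equation}
\log\xi(n,0)=W^*(\log\log n)+O\big((\log\log n)^{0.4}\big)\qquad\text{a.s.}
\end{equation}
Both assertions follow, from the reflection principle and the law of the iterated logarithm.\qed

\section{Renormalization of harmonic functions}\label{s:rg}

At each scale we construct an exact linear relation satisfied by all harmonic functions. Its kernel need not be positive, and this freedom lets us keep its random part small in total variation.

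Put $g_0:=\frac8\pi E[(\omega_0(e_1)-\omega_0(-e_1))^2]$, which is of order $\delta^2$ by (\ref{nondeg}). Let $r_0:=1$ and
\begin{equation}\label{scales}
\eps_k^{-2}:=g_0^{-1}+\tfrac12\log r_k,\qquad t_k:=\log\eps_k^{-2},\qquad L_k:=\exp(t_k^{3/4}),\qquad r_{k+1}:=L_kr_k.
\end{equation}
As $\delta\to0$, uniformly in $k$, we have $L_k\to\infty$, $L_k=\eps_k^{-o(1)}$, $\eps_{k+1}/\eps_k\to1$ and $L_{k+1}/L_k\to1$. We use this without comment. We usually drop the index $k$, and mark level $k+1$ by a prime.

At level $k$ we measure lengths in units of $r=r_k$. The lattice is then $r^{-1}\Z^2$, the symbol $\int dx$ stands for $r^{-2}\sum_x$, and $\nabla$ is the difference quotient of step $1/r$. An operator $Q$ has a kernel $Q(x,y)$ with respect to $dy$, and we write
$$|Q|(x):=\int|Q(x,y)|dy,\qquad[Q]_\rho:=\max_{|x|\le\rho}|Q|(x).$$
Passing to the units of the next level multiplies kernels by $L^2$ and does not change $|Q|$. We identify convolution operators with their kernels. The norms $\|\cdot\|_j$ refer to $P$, and $m:=10^4$. ``Symmetric'' means invariant under the rotation by $\pi/2$.

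A random field is \emph{local} if its value at $x$ depends only on the environment in $B(x,1)$. For a centered local field $F$, splitting the unit squares into finitely many independent families gives the Marcinkiewicz--Zygmund inequality
\begin{equation}\label{MZ}
\Big\|\int F(x)dx\Big\|_m^2\le C\int\max_{|y-x|\le2}\|F(y)\|_m^2\,dx .
\end{equation}

A deterministic convolution $p$ is \emph{regular} if it is symmetric, supported in $B_1$, and
$$\int p=1,\qquad|p|+|\nabla p|\le C_0,\qquad1-\hat p(\vartheta)\ge\min(|\vartheta|^2,1)/C_0\quad\text{on }[-\pi r,\pi r]^2 .$$
Its diffusivity $D:=\frac14\int|x|^2p(x)dx$ is then bounded away from $0$ and $\infty$. Fix a smooth radial probability density $\eta$ supported in the disc of radius $1/1000$. Let $\eta_L$ be the restriction of $\eta(\cdot/L)$ to the lattice, normalized to have mass one. We fix $C_0$ so large that the simple random walk kernel, and $\eta_1$ on all fine enough lattices, are regular with $C_0/2$ in place of $C_0$.

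\begin{proposition}\label{p:rg}
There is $K$ such that, for small $\delta$ and every $k$, there is an operator
$$A=I-p-Q,\qquad Q=\beta+\gamma,$$
with the following properties.
\begin{itemize}
\item[(H1)] $p$ is regular. The rows $\beta(x,\cdot)$ and $\gamma(x,\cdot)$ are local, supported in $B(x,1)$ and of mass zero. They are covariant under lattice translations and the rotation by $\pi/2$.
\item[(H2)] $Au(x)=0$ whenever $u$ is harmonic in $B(x,1)$.
\item[(H3)] $E\beta=0$, $\ |\beta(x,y)|\le\eps^{0.8}$ and $\|\beta(x,y)\|_m\le K\eps$.
\item[(H4)] $[Q]_1\le3$, $\ \|[Q]_1\|_m\le\eps L^{0.1}$ and $\|[\gamma]_1\|_{20}\le\eps^{20}$.
\end{itemize}
Further, define $\langle F,\tilde F\rangle:=\int{\rm Cov}(F(0),\tilde F(x))dx$ for stationary fields, and
$$\dd(x):=\int\beta(x,y)(y-x)dy,\qquad\sigma^2:=\langle\dd_1,\dd_1\rangle,\qquad g:=\frac{\sigma^2}{2\pi D^2}.$$
Then
\begin{equation}\label{geps}
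|g-\eps^2|\le C\eps^2/\log L .
\end{equation}
\end{proposition}

By (\ref{sym}), $\langle\dd_i,\dd_j\rangle=\sigma^2\one_{\{i=j\}}$. The number $g$ does not depend on the unit of length. We first construct an approximate inverse of $I-p$ with bounded range.

\begin{lemma}\label{l:par}
Let $p$ be regular and let $L$ be any large number. There are symmetric convolutions $G=I+G^\circ$ and $S$, supported in $B_{L/100}$, such that $G(I-p)=I-S$ and
\begin{gather}
\nabla^j(S-\eta_L)=O(L^{-3-j}),\qquad j=0,1,2,\label{Sest}\\
\nabla G^\circ=O(1),\qquad\nabla G^\circ(x)=-\frac x{2\pi D|x|^2}+O\Big(\frac1{|x|^2}+\frac1L\Big)\quad\text{for }|x|\ge1.\label{Gest}
\end{gather}
In particular, $G^\circ(x)=\frac1{2\pi D}\log\frac L{1+|x|}+O(1)$ on $B_L$. The constants are absolute.
\end{lemma}

\noindent{\it Proof.} Put
$$F:=I+p+\dots+p^9-F_0,\qquad F_0(x):=\int_{[-\pi r,\pi r]^2}(1-\cos\vartheta\cdot x)\frac{\hat p(\vartheta)^{10}}{1-\hat p(\vartheta)}\frac{d\vartheta}{(2\pi)^2}.$$
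Then $(I-p)F=I$. By summation by parts, $\hat p$ and all its derivatives are $O(1/(1+|\vartheta|))$. By symmetry, $1-\hat p=D|\vartheta|^2+O(|\vartheta|^4)$. Subtract from $\hat p^{10}/(1-\hat p)$ a smooth radial cutoff of $1/(D|\vartheta|^2)$. The derivatives of order $j$ of the remainder are $O(|\vartheta|^{-j})$ for $|\vartheta|\le1$ and $O(|\vartheta|^{-10})$ for $|\vartheta|\ge1$. Integration by parts on dyadic shells then gives
$$F_0(x)=\frac{\log|x|}{2\pi D}+{\rm const}+O(|x|^{-2}),$$
where each of up to four differences gains a factor $1/|x|$ in the error. Also $\nabla F_0$ is bounded.

Let $G$ be $F-\eta_LF$ multiplied by a smooth radial cutoff, equal to $1$ on $B_{L/400}$ and to $0$ outside $B_{L/200}$. Define $S:=I-(I-p)G$. Then $S=\eta_L$ on $B_{L/500}$. For $L/600\le|x|\le L$, the mean value property of the logarithm gives $\nabla^j(F-\eta_LF)=O(L^{-1-j})$ for $j\le4$. Since $I-p$ is bounded by second differences, (\ref{Sest}) follows. Finally $\nabla\eta_LF=O(1/L)$, which gives (\ref{Gest}).\qed

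\medskip\noindent{\it Proof of Proposition \ref{p:rg}.}
At level $0$ take $A=I-\Pi$, $p=E\Pi$ and $\gamma=0$. Then $g=g_0$, and (H1)--(H4) hold if $K$ is large and $\delta$ is small. Assume (H1)--(H4) and $\eps^2/2\le g\le2\eps^2$ up to level $k$. Constants $C$ may depend on $K$, and $\delta$ is chosen last.

\medskip\noindent
(i) \emph{The next operator.} Take $G$ and $S$ from Lemma \ref{l:par}. Since $GA=I-S-GQ$,
\begin{equation}\label{tel}
\sum_{n=0}^{29}(GQ)^nGA=I-S-\sum_{n=1}^{29}(GQ)^nS-(GQ)^{30}.
\end{equation}
All these operators have range at most $L/3$. Call $x$ \emph{good} if $|Q|\le\eps^{0.9}$ on $B(x,L/2)$, and \emph{bad} otherwise. By (H4) and Markov's inequality,
\begin{equation}\label{bad}
P\big[[Q]_{L^4}>\eps^{0.9}\big]\le\eps^{500}.
\end{equation}
Let $\tilde\beta$ have the rows of $\sum_{n=1}^{29}(GQ)^nS$ at good points, and zero rows at bad points. Put
$$p':=S+E\tilde\beta,\qquad\beta':=\tilde\beta-E\tilde\beta .$$
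At a good point, the row of $A'$ is that of (\ref{tel}), so that $\gamma'=(GQ)^{30}$. At a bad point $x$, we put $Q'u(x):=\bar u(x)-p'\bar u(x)$, where $\bar u$ is harmonic in $B(x,L/2)$ and equal to $u$ outside; we then set $\gamma':=Q'-\beta'$.

Property (H2) and the statements on rows in (H1) are clear. As $|G|\le CL^2$, the kernel $\tilde\beta$ and its gradient in the second variable are bounded by $L^C\eps^{0.9}$. This gives the pointwise bound in (H3). With (\ref{Sest}), it also shows that in the new units $p'-\eta_1$ and its gradient are $o(1)$. Since $p'-\eta_1$ is symmetric and of mass zero, its Fourier transform is $o(1)\min(|\vartheta|^2,1)$. Hence $p'$ is regular, and $|Q'|\le3$. The bound on $\gamma'$ in (H4) follows from (\ref{bad}).

By (\ref{bad}) and the bound on $\gamma$, we have for each entry of the kernels
\begin{equation}\label{expand}
\Big\|\tilde\beta-\sum_{n=1}^j(G\beta)^nS\Big\|_{20}\le L^C\eps^{0.9(j+1)},\qquad j=1,2,3.
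\end{equation}
In particular, $E\tilde\beta=O(L^C\eps^{1.8})$.

\medskip\noindent
(ii) \emph{Good points.} Let $T:=L^2G(Q-EQ)S$. At good points, the kernel of $\tilde\beta$ in the new units is $T+O(L^C\eps^{1.8})$. Since the rows of $Q$ have mass zero, $|QS(z,y)|\le CL^{-3}|Q|(z)$. So $T(x,y)$ is a sum of $O(L^2)$ centered variables indexed by unit squares. They have a bounded range of dependence and $m$-norms at most $C\eps L^{-0.9}\log L$. The cumulant of order $j\in[3,m]$ of $T(x,y)$ is therefore at most $(\eps L^{-0.2})^j$.

To find the variance, expand $S$ to first order. By (\ref{MZ}), up to an error of $2$-norm $O(\eps/L)$,
$$T(x,y)=\int\Psi(z)\cdot\dd(z)dz,\qquad\Psi(z):=L^2G^\circ(x-z)\nabla S(z-y).$$
Here $\int|\Psi|^2$ is bounded by an absolute constant, and $\int|\Psi(z)|\,{\rm osc}_{B(z,2)}\Psi\,dz\le CL^{-1}\log^2L$. So the variance is $\sigma^2\int|\Psi|^2+o(\eps^2)$. Recall that $\sigma^2\le4\pi D^2\eps^2$. Expressing the $m$-th moment through cumulants, we get $\|T(x,y)\|_m\le C_1\eps$, with $C_1$ \emph{independent of $K$}. This proves (H3) at the next level if $K\ge3C_1$.

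Let $\Sigma_1:=[Q]_{2L}$, so that $\|\Sigma_1\|_m\le\eps L^{0.2}$. The identity part of $G$ contributes at most $C\Sigma_1/L$ to $|GQS|(x)$ on $B_L$. By (\ref{Gest}), the rows of $G^\circ QS$ are $C\Sigma_1$-Lipschitz in $x$ for the norm $|\cdot|$. Using a $1/L$-net of $B_L$, we find that the maximum of $|Q'|$ over the good points of $B_L$ has $m$-norm at most $C\eps L^{4/m}$.

\medskip\noindent
(iii) \emph{Bad points.} Let $z\in B_{2L}$ satisfy $|Q|(z)=\Sigma_1$, and let $\Sigma_2$ be the maximum of $|Q|$ on $B_{2L}\setminus B(z,4)$. Let $|x|\le L$, and let $u$ be harmonic in $B(x,L/2)$ with $|u|\le1$. On $B(x,L/4)$,
$$u=Su+GQu=Su+Gv+O(L^2\Sigma_2),\qquad v:=\one_{B(z,4)}Qu .$$
We have $|v|\le\Sigma_1w$, where $w:={\rm osc}_{B(z,5)}u$. If $|z-x|>L/10$, then $Gv(x)=0$. Otherwise, let $\rho$ be a large constant. By (\ref{Gest}), $Gv$ oscillates by at most $Cw/\rho$ on the boundary of $B(z,\rho)$, since the logarithm is constant on circles. The maximum principle gives
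$$w\le C\rho/L+Cw/\rho+CL^2\Sigma_2,$$
and hence $w\le C/L+CL^2\Sigma_2$. As $|Gv(x)|\le C\Sigma_1w\log L$, we obtain at bad points of $B_L$
$$|Q'|(x)\le C\Sigma_1L^{-1}\log L+L^C\Sigma_2+L^C\eps^{1.8}.$$
If there is such a point, then $\Sigma_2\le\eps^{-0.9}\Sigma_1\Sigma_2$. Moreover $\|\Sigma_1\Sigma_2\|_m\le L^C\eps^2$, by a sum over pairs of independent cells. So the maximum of $|Q'|$ over the bad points of $B_L$ has $m$-norm at most $\eps$. This completes (H4).

\medskip\noindent
(iv) \emph{The flow of $g$.} Let $\kappa$ be the supremum of $|E[\beta(x_1,y_1)\beta(x_2,y_2)\beta(x_3,y_3)]|$. We show that
\begin{equation}\label{flow}
g'=g-\tfrac12g^2\log L+O(\eps^4+\kappa).
\end{equation}
We compute in the old units. Applying $G(I-p)=I-S$ to $|x|^2/4$, we see that $S$ has diffusivity $D\int G$. In particular $\int G$ is of order $L^2$. Put $J:=\beta G$ and
$$\Gamma(x):=-\frac{x}{2\pi D|x|^2}\one_{\{2<|x|<L/2\}},\qquad\varrho(x):=\Big(\frac1{(1+|x|)^2}+\frac1L\Big)\one_{\{|x|\le L\}}.$$
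The rows of $J$ are local and of mass zero, and by (\ref{Gest})
\begin{equation}\label{J}
\|J(x,z)-\dd(x)\cdot\Gamma(x-z)\|_m\le C\eps\varrho(x-z).
\end{equation}
A bounded shift of the argument changes $\Gamma$ by $O(\varrho)$. Also
\begin{equation}\label{ints}
\int\frac{\varrho(x)}{1+|x|}dx\le C,\qquad\sigma^2\int\Gamma_1^2=\sigma^2\int\Gamma_2^2=\tfrac12g\log L+O(\eps^2).
\end{equation}
By locality, $E[J\beta]$ is a symmetric convolution supported in $B_3$, of mass zero and of size $O(\eps^2)$. Since $S$ changes $|x|^2$ only by a constant, (\ref{expand}) gives
\begin{equation}\label{Dnew}
D'=(D+O(\eps^2))\int G .
\end{equation}

The operator $S$ fixes linear functions. So (\ref{expand}) also gives $\dd_1'=G(F_1+F_2+F_3)$, up to an error of norm $L^C\eps^{3.6}$, where $F_n:=J^{n-1}\dd_1$. These fields are centered by symmetry. Hence
$$\sigma'^2=\Big(\int G\Big)^2\Big(\sigma^2+2\langle F_1,F_2\rangle+\langle F_2,F_2\rangle+2\langle F_1,F_3\rangle+O(\eps^4)\Big).$$
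A third moment of centered local fields vanishes unless the three points are within distance $4$. Thus $\langle F_1,F_2\rangle=O(\kappa)$. A fourth moment is the sum of three pairings and of a cumulant. The cumulant vanishes unless the four points are within distance $6$, and so contributes $O(\eps^4)$. We evaluate the pairings by (\ref{J}) and (\ref{ints}), with errors $O(\eps^4)$. Consider first
$$\langle F_2,F_2\rangle=\iiint{\rm Cov}\big(J(0,z)\dd_1(z),\,J(x,y)\dd_1(y)\big)\,dx\,dy\,dz .$$
Pairing the two factors $J$ forces $|x|,|y-z|\le2$, and gives $\sigma^4\int|\Gamma|^2$. The crossed pairing forces $|y|,|x-z|\le2$, and gives $\sigma^4\int\Gamma_1(-z)\Gamma_1(z)dz$. Consider next
$$\langle F_1,F_3\rangle=\iiint E\big[\dd_1(x)J(0,y)J(y,z)\dd_1(z)\big]\,dx\,dy\,dz .$$
Pairing $\dd_1(x)$ with $J(0,y)$ leaves the factor $EF_2=0$. Pairing it with $\dd_1(z)$ leaves the factor $\int J(y,z)dz=0$. Pairing it with $J(y,z)$ gives $\sigma^4\int\Gamma_1(-y)\Gamma_1(y)dy$. As $\Gamma$ is odd,
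$$\langle F_2,F_2\rangle+2\langle F_1,F_3\rangle=(2-1-2)\,\sigma^4\int\Gamma_1^2+O(\eps^4)=-\tfrac12\sigma^2g\log L+O(\eps^4).$$
Together with (\ref{Dnew}), this proves (\ref{flow}).

\medskip\noindent
(v) \emph{The third moment.} Let $T_n:=L^2(G\beta)^nS$. By (\ref{expand}), a third moment of $\beta'$ at base points $x_1,x_2,x_3$ is, up to $O(\eps^4)$, the sum of $E[T_1T_1T_1]$ and of three terms of the form $E[T_1T_1(T_2-ET_2)]$. By locality, the first is at most $C\kappa L^2(L^{-1}\log L)^3\le\kappa/4$.

The variation of $G$ on $B(x,3)$ is at most $C\Lambda(x)$, where $\Lambda(x):=\one_{\{|x|\le L\}}\log\frac{4L}{1+|x|}$. Therefore $|E[T_1(x_1,y_1)\beta(z,w)]|\le C\eps^2\Lambda(z-x_1)/L$. In a term of the second kind, the pairings thus contribute at most
$$\frac{C\eps^4}{L^3}\iint\frac{\Lambda(z-x_1)\Lambda(z'-x_2)\Lambda(z-x_3)}{1+|z-z'|}\,dz\,dz'\le C\eps^4 .$$
The cumulant contributes $O(\eps^4L^{-1}\log^3L)$. So $\kappa'\le\kappa/4+C\eps^4$. Since $\kappa_0\le C\eps_0^3$, we get $\kappa_j\le C(\eps_j^4+2^{-j}\eps_j^3)$ for $j\le k$.

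Now (\ref{flow}) reads $1/g_{j+1}=1/g_j+\frac12\log L_j+O(1+2^{-j}/\eps_j)$. Summing over $j$,
$$|g_{k+1}^{-1}-\eps_{k+1}^{-2}|\le C(k+1+\eps_0^{-1})\le C\eps_{k+1}^{-2}/\log L_{k+1},$$
because $\eps_j^{-2}/\log L_j$ increases by at least $1/4$ at each step. This gives (\ref{geps}) and closes the induction.\qed

\section{Proof of Lemma \ref{l:rough}}\label{s:apriori}

We return to the original units. Fix a small absolute constant $\alpha_0$. Call $x$ \emph{$\rho$-round} if the exit point $\mathsf x$ of the walk from $B(x,\rho)$ satisfies
$$\Big|E^x_\omega F\Big(\frac{\mathsf x-x}\rho\Big)-\oint F\Big|\le\alpha_0$$
for all $1$-Lipschitz $F$, where $\oint$ is the mean over the unit circle. From such a point, the walk exits within $\rho/10$ of any given point of the circle with probability at least $c$. Put $\eps(\rho):=(g_0^{-1}+\frac12\log\rho)^{-1/2}$.

\medskip\noindent
(i) We show that there is an absolute constant $\rho_0$ such that
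\begin{equation}\label{round}
\varpi(\rho):=P[\text{some point of $B_\rho$ is not $\rho$-round}]\le\eps(\rho)^{100},\qquad\rho\ge\rho_0 .
\end{equation}
We choose constants $\alpha,s,1/\ell,\theta$ in this order, each small in terms of the previous ones. Since $r_1=\delta^{-o(1)}$, a coupling with the simple random walk gives $\varpi(\rho)=0$ for $\rho_0\le\rho\le\ell r_1$.

Call $x$ \emph{$\rho$-flat} if $|u(x)-\eta_\rho u(x)|\le\theta\sup|u|$ for all $u$ harmonic in $B(x,\rho)$. For $r_{k+1}\le\rho<r_{k+2}$, apply Lemma \ref{l:par} at level $k$, with $\rho/r_k\le L_k^3$ in place of $L$. The identity $u=Su+GQu$ and (\ref{bad}) show that all points of $B_\rho$ are $\rho$-flat, except with probability at most $\eps(\rho)^{100}$.

Call a point \emph{defective} if it is not both $\rho$-round and $\rho$-flat. We claim that $y$ is $\ell\rho$-round if all defective points of $B(y,\ell\rho)$ lie within $10\rho$ of one point $z$ of this ball. By independence, the claim gives $\varpi(\ell\rho)\le C(\varpi(\rho)+\eps(\rho)^{100})^2$ for $\rho\ge r_1$, and (\ref{round}) follows by induction.

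To prove the claim, rescale $B(y,\ell\rho)$ to the unit disc. Given a $1$-Lipschitz $F$ with $F(0)=0$, take a Fej\'er mean of $F$. This gives a classical harmonic polynomial $H$, of bounded degree and coefficients, with $H(0)=\oint F$ and $|H-F|\le\alpha_0/10$ on the unit circle. Let $u(x)$ be the mean of $H$ at the exit point from the disc, for the walk started at $x$. Consider
$$\Phi(x):=u(x)-H(x)-\alpha\log\frac4{|x-z|}-\alpha(4-|x|^2).$$
We have $\Phi\le0$ on the outer boundary and for $|x-z|\le s$. Suppose that $\Phi$ has a maximum larger than $\alpha$, at a point $x$. No point near $x$ is defective. If $|x|\le1-1/\ell$, flatness and Taylor's formula give
$$\Phi(x)\le\eta_\rho\Phi(x)+C\theta+C_s\ell^{-3}-c\alpha\ell^{-2},$$
which is impossible. If $|x|>1-1/\ell$, then by roundness the walk leaves the disc before leaving $B(x,4/\ell)$ with probability at least $c$. Optional stopping gives $\Phi(x)\le(1-c)\Phi(x)+C_s/\ell$, which is also impossible.

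Arguing likewise for $H-u$, we get $|u-H|\le\alpha(5+\log\frac4{|x-z|})$. One of the circles of radii $\sqrt\alpha$ and $3\sqrt\alpha$ about $0$ is at distance at least $\sqrt\alpha$ from $z$. The maximum principle inside it gives $|u(0)-H(0)|\le C\sqrt\alpha$, and the claim follows.

\medskip\noindent
(ii) \emph{Proof of (a) and (c).} By (\ref{round}) and Borel--Cantelli, every $x$ outside some ball $B_{R_*}$ is $\rho$-round for all powers of two $\rho\in[10^{-5}|x|,|x|]$. Observe the walk at successive exits from balls $B(x,\rho)$ with $|x|/4<\rho\le|x|/2$. The function $|x|^{1/20}$ is strictly subharmonic, so for small $\alpha_0$ it gives a submartingale outside $B_{R_*}$. Hence the walk leaves $B_R$ before returning to $0$ with probability at least $R^{-1/20}/C_\omega$. This proves (a).

In (c), the maximum principle gives a path from $x$ to the boundary of the annulus on which $u\ge u(x)$. By roundness, with probability at least $c$ the walk from $y$ stays in the annulus and closes loops around the origin near both radii $R/2$ and $2R$. It then meets the path, so $u(y)\ge cu(x)$.

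\medskip\noindent
(iii) \emph{Proof of (b).} For $j\ge4$ and a power of two $M\in[16,2^j]$, tile the plane with squares of side $2^j/M$. Put $\rho:=2^j/(100M)$. Call a square \emph{open} if $\rho<\rho_0$, or if all points in it and in its eight neighbours are $\rho$-round. By ellipticity or by roundness, the walk passes from any point of an open square to a given adjacent square with probability at least $c$, without leaving these nine squares.

Closed squares have small probability and a bounded range of dependence. By Menger's theorem and a Peierls count, a rectangle with sides of order $M$ squares has $cM$ disjoint open crossings, except with probability $Ce^{-cM}$. One of these crossings uses at most $CM$ squares. Five such crossings form a connected set of at most $CM$ open squares in $\{2^j\le|x|_\infty\le2^{j+3}\}$, which contains a circuit around $0$ inside $\{|x|_\infty\le2^{j+1}\}$ and reaches beyond $|x|_\infty=2^{j+2}$.

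Let $M_j$ be the least $M$ for which such a set exists. The $M_j$ have uniform exponential tails and a bounded range of dependence in $j$. From any point of the $j$-th circuit, the walk reaches the next circuit before $0$ with probability at least $e^{-CM_j}$. So $\log\Gr_R(0,0)\le C+C\sum_{j\le\log_2R}M_j$, and $P[\Gr_R(0,0)>R^C]\le R^{-4}$ for large $R$. Finally, $E_\omega[\tau_R]$ is at most the sum over $x\in B_R$ of the Green function of $B(x,2R)$ at $(x,x)$. A union bound and Borel--Cantelli give (b).\qed

\section{Proof of Lemma \ref{l:key}}\label{s:key}

We follow a point source through the renormalization. We use the units of Section \ref{s:rg}, and write $|\cdot|_2$ and $|\cdot|_\infty$ for norms in the space variable.

\medskip\noindent
(i) \emph{The source and its charge.} Put $f_k(x):=A_ku(x)$, where $u$ is any function with $u-\Pi u=\one_{\{0\}}$ on $B(x,1)$. By (H2), $f_k$ does not depend on $u$ and is supported in $B_1$. Its \emph{charge}
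$$q_k:=\frac1{D_k}\int f_k$$
does not depend on the unit of length. We have $f_0=\one_{\{0\}}$ and $q_0=4$. The event
$$\Omega_k:=\{[Q]_{5L}\le\eps^{0.9},\ [\gamma]_{5L}\le\eps^{10}\}$$
has probability at least $1-\eps^{100}$. On it, (\ref{tel}) gives
\begin{equation}\label{frec}
f'=G\sum_{n=0}^{29}(QG)^nf .
\end{equation}

Let $\mathcal TF$ be $GF/\int G$, viewed as a density in the units of the next level. Then $|\mathcal TF|_2\le CL^{-1}|GF|_2$. For $F$ supported in $B_1$, (\ref{Gest}) gives
\begin{equation}\label{Tcon}
|\mathcal TF|_2\le C\Big|\int F\Big|+L^{-1/2}|F|_2 .
\end{equation}
We compare the shape $\phi_k:=f_k/\int f_k$ with the deterministic shapes $\bar\phi_0:=\phi_0$ and $\bar\phi_{k+1}:=\mathcal T\bar\phi_k$. These have mass one, and $|\bar\phi_k|_2\le C$ by (\ref{Tcon}). Define at level $k$
$$H_1:=\int J\bar\phi,\qquad H_2:=\int J^2\bar\phi,\qquad Z:=\lambda\int\dd(x)\cdot\Gamma(x)dx,$$
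with $\lambda>0$ chosen so that ${\rm Var}\,Z_k=2(t_{k+1}-t_k)$. All three are centered; for $H_2$, this is because $E[J^2]$ is a convolution of mass zero. The variable $Z_k$ depends only on the environment in $\{1<|x|<L\}$, so the $Z_k$ are \emph{independent}. By (\ref{scales}) and (\ref{geps}),
\begin{equation}\label{clock}
g_k\log L_k=2(t_{k+1}-t_k)+O(\eps_k^2).
\end{equation}
By (\ref{J}) and (\ref{ints}), both $H_1$ and $Z/\lambda$ have variance $g\log L+O(\eps^2)$. So $\lambda=1+O(1/\log L)$. Put $\psi(y):=\int J(x,y)dx-Z$ for $y\in B_1$. Then (\ref{MZ}) gives
\begin{equation}\label{psi}
\|Z\|_m\le C\eps\sqrt{\log L},\qquad\|\psi(y)\|_m\le C\eps .
\end{equation}
Consequently $U:=H_1-Z+H_2-\frac12(H_1^2-EH_1^2)$ is centered, and $\|U\|_{20}\le C\eps$.

\medskip\noindent
(ii) \emph{One step.} We construct variables $\mathcal R_k\ge0$, with $\|\mathcal R_k\|_{20}\le C\eps_k^2$, which have the following property. Suppose that
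\begin{equation}\label{boot}
\Omega_j\text{ holds and }|f_j|_\infty\le\eps_j^{-4}q_j\qquad\text{for all }j\le k .
\end{equation}
Then $q_{k+1}>0$ and
\begin{gather}
\Big|\log\frac{q_{k+1}}{q_k}+(t_{k+1}-t_k)-Z_k-U_k\Big|\le\mathcal R_k,\label{qrec}\\
|f_{k+1}-f_k|_\infty\le Cq_k\log L_k,\qquad f_{k+1}(0)-f_k(0)=\frac{q_k}{2\pi}\big(\log L_k+O(1)\big).\label{fpt}
\end{gather}

We first bound $\Theta:=|\mathcal T(J\bar\phi-H_1\bar\phi)|_2$. The field $v:=J\bar\phi$ is centered, local and supported in $B_L$, with $\|v(z)\|_m\le C\eps/(1+|z|)$. We have
$$G(v-H_1\bar\phi)(x)=v(x)-H_1\bar\phi(x)+\int v(z)\big[G^\circ(x-z)-G^\circ\bar\phi(x)\big]dz .$$
By (\ref{Gest}), the square of the bracket has integral in $x$ at most $CL(1+|z|)$, even after taking a maximum over bounded shifts of $z$. So (\ref{MZ}) and Minkowski's inequality give
$$\|\Theta\|_m^2\le\frac{C\eps^2}{L^2}\Big(\log L+\int_{B_L}\frac{L\,dz}{1+|z|}\Big)\le C\eps^2 .$$
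Let $\chi_0:=0$ and $\chi_{k+1}:=\frac12\chi_k+\Theta_k+\eps_k$. Then $\|\chi\|_m\le C\eps$. By (H3), also $\chi\le L^C\eps^{0.8}$ surely.

We show by induction that $|\phi-\bar\phi|_2\le\chi$ under (\ref{boot}). Put $F:=\sum_{n\le29}(QG)^n\phi$. By (\ref{boot}), the terms containing $\gamma$ are $O(L^C\eps^6)$ uniformly. By (H3), $|J^n\phi|_\infty\le L^C\eps^{0.8n}$ for $n\ge1$. Hence
\begin{gather*}
|F-\phi-J\bar\phi|_\infty\le L^C\eps^{1.6},\\
\int F=1+H_1+H_2+\int\psi\,(\phi-\bar\phi)+O(L^C\eps^{2.4}).
\end{gather*}
Since $\phi'=\mathcal T(F/\int F)$, the function $\phi'-\bar\phi'$ differs from $\mathcal T(\phi-\bar\phi)+\mathcal T(J\bar\phi-H_1\bar\phi)$ by at most $\eps$ in the norm $|\cdot|_2$. By (\ref{Tcon}), $|\phi'-\bar\phi'|_2\le\chi'$.

By (\ref{frec}) and (\ref{Dnew}), $q'/q=(1+O(\eps^2))\int F$. Taking logarithms and using (\ref{clock}), we obtain (\ref{qrec}) with $\mathcal R:=C\eps^2+|\psi|_2\chi$. The bound on $\mathcal R$ follows from (\ref{psi}). Finally, $f'=f+G^\circ f+O(qL^C\eps^{0.8})$, and Lemma \ref{l:par} gives (\ref{fpt}).

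\medskip\noindent
(iii) \emph{Summing the errors.} Let $\mathcal F_i$ be generated by the environment within lattice distance $2r_i$ of $0$, and let it be trivial for $i<0$. Then $U_k$ is $\mathcal F_{k+1}$-measurable. We claim that
\begin{equation}\label{mix}
\|E[U_k\mid\mathcal F_i]\|_{20}\le C2^{-(k-i)}\eps_k+C\eps_k^5,\qquad i\le k+1 .
\end{equation}
We may assume $0\le i<k$. Resample the variables generating $\mathcal F_i$, and mark the resulting objects by a hat. At each level $j\ge i$, only the rows in $B_3$ change. Let $\Delta_j:=[Q_j-\hat Q_j]_3$. On $\Omega_j\cap\hat\Omega_j$, (\ref{tel}) shows that both $\Delta_{j+1}$ and the kernel of $\beta_{j+1}-\hat\beta_{j+1}$ are bounded by
$$(CL_j^{-1}\log L_j+L_j^C\eps_j^{0.9})\Delta_j\le L_j^{-1/2}\Delta_j .$$
Off this event they are bounded by $C$. Start from $\|\Delta_i\|_{20}\le C\eps_iL_i^{0.1}$. We find that $\sup_{x,y}|\beta_k(x,y)-\hat\beta_k(x,y)|$ has $20$-norm at most the right side of (\ref{mix}). Now $|U_k-\hat U_k|$ is at most $C$ times this supremum, and $E[\hat U_k\mid\mathcal F_i]=0$. This proves (\ref{mix}).

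We use the martingale decomposition of Hannan \cite{Ha}. Write $U_k$ as the sum of the differences
$$E[U_k\mid\mathcal F_{k+1-s}]-E[U_k\mid\mathcal F_{k-s}],\qquad0\le s\le\log_2(1/\eps_k),$$
and of a remainder. By (\ref{mix}), the remainder has $20$-norm $O(\eps_k^2)$. For fixed $s$, the differences are martingale increments of $20$-norm $O(2^{-s}\eps_k)$.

For integers $n$ and $1\le l\le4n$, consider the indices $k$ with $t_k\in[n,n+l]$. Over these indices, $\sum\eps_k^2\le Cln^{-3/4}$. Let $\mathcal E(n,l)$ be the maximum of $|\sum U_k|+\sum\mathcal R_k$ over intervals of such indices. Burkholder's inequality for each $s$ gives
$$\|\mathcal E(n,l)\|_{20}\le C(ln^{-3/4})^{1/2}+Cln^{-3/4}\le Cl^{0.45}n^{-0.2}.$$
So the bound
\begin{equation}\label{window}
\mathcal E(n,l)\le l^{0.45}n^{-0.1}
\end{equation}
fails with probability at most $Cn^{-2}$.

Let $\Omega^*$ be the event on which all $\Omega_k$ hold, (\ref{window}) holds for all $n\ge\lfloor t_0\rfloor$ and all powers of two $l\le4n$, and $|\sum_{j<k}Z_j|\le t_k^{0.6}$ for all $k$. Apply Kolmogorov's inequality on dyadic ranges of $t_k$ for the last condition. Since $t_0\to\infty$ as $\delta\to0$, we get $P[\Omega^*]\ge1/2$.

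On $\Omega^*$, suppose that (\ref{boot}) holds below level $k$. Then (\ref{qrec}), (\ref{fpt}) and (\ref{window}) give
\begin{equation}\label{growth}
q_k=\exp\big(t_0-t_k+O(t_k^{0.6})\big),\qquad|f_k|_\infty\le\exp(t_0+Ct_k^{0.6}),
\end{equation}
where we used $e^{-t_j}\log L_j\le3(t_{j+1}-t_j)$. As $\eps_k^{-4}=e^{2t_k}$, this implies (\ref{boot}) at level $k$. Hence (\ref{qrec}), (\ref{fpt}) and (\ref{growth}) hold on $\Omega^*$ for all $k$.

\medskip\noindent
(iv) \emph{The potential.} From now on we use the original units, and constants may depend on $\delta$ and be random. Put $\bar t_k:=\log\log r_k=t_k+\log2+O(e^{-t_k})$ for $k\ge1$. On $\Omega^*$, let $V$ be constant on $[0,\bar t_1)$ and on each $[\bar t_k,\bar t_{k+1})$, with
$$\int_0^{\bar t_k}e^{V}=f_k(0),\qquad k\ge1 .$$
By (\ref{fpt}), on $[\bar t_k,\bar t_{k+1})$ we have
\begin{equation}\label{Vq}
V=\log q_k+t_k-\log\pi+O(t_k^{-3/4}).
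\end{equation}

The $Z_k$ are independent and centered, with variances $2(t_{k+1}-t_k)\le e^{-t_k/2}$, and $\|Z_k\|_m\le C\|Z_k\|_2$. Apply Skorokhod's embedding separately to each block $\{k:n\le t_k<n+1\}$. This couples the partial sums in the block with a Brownian motion, run for their total variance, with a maximal error of mean $O(e^{-cn})$. Concatenating these Brownian motions, we obtain $W$ such that almost surely
\begin{equation}\label{embed}
\sum_{j<k}Z_j=W(t)+{\rm const}+O(e^{-ct}),\qquad\bar t_k\le t\le\bar t_{k+1}.
\end{equation}
Now (\ref{qrec}), (\ref{window}), (\ref{Vq}) and (\ref{embed}) give (\ref{VW}) on $\Omega^*$ for $t\le2s$. Summing over dyadic intervals gives it for all $s\le t$.

\medskip\noindent
(v) \emph{The function $a$.} We stay on $\Omega^*$. For large $n$, let $R:=10r_n$ and $u_n:=\Gr_R(0,0)-\Gr_R(\cdot,0)$. Then $u_n(0)=0$, and $0\le u_n\le R^{1/10}$ by Lemma \ref{l:rough}(a). For $k\le n$ we have $u_n=p_ku_n+Q_ku_n-f_k$ on $B_{r_k}$. Put $M_k:=\max_{B_{2r_k}}u_n$. Since $p_k$ is Lipschitz and $\Omega_k$ holds, subtracting the identities at $x$ and at $0$ gives
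\begin{equation}\label{aest}
|u_n(x)-f_k(0)+f_k(x)|\le L_{k-1}^{-1/2}M_k,\qquad|x|\le2r_{k-1}.
\end{equation}
In particular $M_{k-1}\le2|f_k|_\infty+L_{k-1}^{-1/2}M_k$. Iterating this and using (\ref{growth}),
$$M_k\le C\exp(Ct_k^{0.6})+(r_k/r_n)^{1/2}R^{1/10}.$$
The last term vanishes as $n\to\infty$. Let $a$ be a pointwise subsequential limit of $(u_n)$, chosen measurably. Then $\Pi a-a=\one_{\{0\}}$.

Let $r_{k-2}<|x|\le r_{k-1}$. As $f_{k-2}(x)=0$, (\ref{fpt}) and (\ref{growth}) show that $f_k(x)$ and $f_k(0)-f_{k-2}(0)$ are $O(e^{-t_k/2})$. In the limit, the right side of (\ref{aest}) is $O(\exp(-t_k^{3/4}/3))$. This proves (\ref{scale}), with $z=0$.

\medskip\noindent
(vi) \emph{Removing the event $\Omega^*$.} By ergodicity, almost surely there is a site $z$ such that the environment seen from $z$ belongs to $\Omega^*$. Take the first such site in a fixed enumeration, and construct $a$ and $V$ around it. Replacing $|x-z|$ by $|x|$ does not affect (\ref{scale}). Moving the centre to $z$ shifts $\Gamma$ by $z/r_k$ in the definition of $Z_k$. By (H3), this changes $Z_k$ by at most $L_k^C|z|/r_k$. So (\ref{embed}) holds for the shifted variables with the same $W$, and (\ref{VW}) follows as before.\qed

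\section{Further remarks}

1. The potential has no drift because of an exact cancellation. At scale $r$, put $t=\log\log r$. By (\ref{flow}), the disorder is $g\sim2/\log r$, whatever its initial value. The logarithm of the charge then has variance $2t$ and mean $-t$, to leading order. But the number of dyadic scales per unit of $t$ is of order $e^t$. The two factors cancel in (\ref{Vq}). A constant larger than $2$ in the asymptotics of $g$ would make $\int^\infty e^V$ finite and the walk transient. In dimension one, the absence of drift is an assumption on the law of the environment. In the plane it is produced by the renormalization.

\medskip\noindent
2. Assumption (\ref{nondeg}) cannot be dropped, as the simple random walk shows. Assumption (\ref{small}) serves to start the inductions in Sections \ref{s:rg}--\ref{s:key}. We expect both theorems to hold for every uniformly elliptic i.i.d.\ environment satisfying (\ref{sym}) and (\ref{nondeg}), but we have no proof of this.

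\end{document}
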